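\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\def\R{{\mathbb R}}
\def\Sp{{\mathbb S}}
\def\K{{\mathcal K}}
\def\E{{\mathcal E}}
\def\V{{\mathcal V}}
\def\Op{\operatorname{Op}}

\begin{document}

\title[Prescribing maximal sections]
{Convex bodies with prescribed volumes and positions of maximal sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that near a generic smooth convex body in $\R^d$, $d\ge3$, and near every centrally symmetric one, the volumes and the positions of the maximal hyperplane sections can be prescribed arbitrarily and determine the body. This describes all smooth bodies near the ball whose maximal sections have constant volume. In $\R^3$, no smooth body is determined by the areas of its maximal sections. All bodies are assumed to have positive curvature.
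\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$ and let $\Sp=\Sp^{d-1}$ be the unit sphere in $\R^d$. For a convex body $K\subset\R^d$, put
$$
A_K(u,t)=\mathrm{vol}_{d-1}(K\cap(u^\perp+tu)),\qquad u\in\Sp,\quad t\in\R .
$$
The {\it maximal section function} and the {\it projection function} of $K$ are
$$
M_K(u)=\max_{t}A_K(u,t),\qquad P_K(u)=\mathrm{vol}_{d-1}(K|u^\perp).
$$
Denote by $\K$ the class of convex bodies with $C^\infty$ boundary of positive Gauss curvature. Identifying a body with its support function, we regard $\K$ as an open subset of $C^\infty(\Sp)$. For $K\in\K$ the maximum above is attained at a single point $t=\tau_K(u)$, and we call $\tau_K$ the {\it position function}. The function $M_K$ is even and $\tau_K$ is odd.

If $K$ is origin-symmetric, then $\tau_K\equiv0$, and $M_K$ determines $K$ among the origin-symmetric bodies, \cite{Ga}. E. Makai, H. Martini and T. \'Odor \cite{MMO} proved that, conversely, $\tau_K\equiv0$ forces the symmetry.

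In the 1920s T. Bonnesen asked whether $M_K$ and $P_K$ together determine $K$, and whether $K$ must be a ball when both are constant, see \cite{BF}. In 1969 V. Klee \cite{Kl} posed the same two questions for $M_K$ alone.

Klee's questions have been answered by special examples. R. Gardner, D. Ryabogin, V. Yaskin and A. Zvavitch \cite{GRYZ} found a symmetric and an asymmetric body with the same maximal section function. F. Nazarov, D. Ryabogin and A. Zvavitch constructed non-spherical bodies with $M_K\equiv const$, first for $d=4$, \cite{NRZ1}, and then for all $d$, \cite{NRZ2}. In \cite{NRZ1} they also answered Bonnesen's first question negatively in even dimensions. All these examples are bodies of revolution, found by solving problems in one variable. They do not tell which bodies are determined by $M_K$, or what the set of all bodies with a given $M_K$ looks like.

Our main results address these two problems. The first one says that the information missing from $M_K$ is exactly the position function.

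\begin{theorem}\label{main}
For every $d\ge3$ there is an open dense set $\mathcal U\subset\K$, containing all centrally symmetric bodies of $\K$, with the following property. Each $K_0\in\mathcal U$ has a neighborhood $\mathcal O$ such that, for every even function $M$ and every odd function $\tau$ sufficiently close in $C^\infty(\Sp)$ to $M_{K_0}$ and $\tau_{K_0}$, there is exactly one $K\in\mathcal O$ with
$$
M_K\equiv M,\qquad \tau_K\equiv\tau .
$$
This body depends smoothly on $M$ and $\tau$.
\end{theorem}

Keeping $M$ fixed and varying $\tau$, we obtain all bodies near $K_0$ with the same maximal section function. For the unit ball $B$ this is a complete local solution of Klee's second problem in the smooth category.

\begin{corollary}\label{klee}
The map $K\mapsto\tau_K$ is a bijection from a neighborhood of $B$ in $\{K\in\K:\,M_K\equiv M_B\}$ onto a neighborhood of $0$ in the space of odd smooth functions. For every odd $\phi\in C^\infty(\Sp)$ there is a smooth family of bodies $K_\varepsilon$, defined for small $|\varepsilon|$, with $M_{K_\varepsilon}\equiv M_B$ and with support functions $1+\varepsilon\phi+O(\varepsilon^2)$.
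\end{corollary}

In three dimensions, where Klee's problem originated, non-uniqueness holds without exceptions.

\begin{theorem}\label{three}
If $d=3$, no body $K\in\K$ is determined by $M_K$ up to congruence. Moreover, every neighborhood of $K$ in $\K$ contains smooth manifolds of arbitrarily large dimension consisting of bodies $K'$ with $M_{K'}\equiv M_K$.
\end{theorem}

For a body of revolution, $M_K=P_K$ in the direction of the axis. Without rotational symmetry, the gap between the two functions can be made almost constant.

\begin{theorem}\label{bon}
For every $d\ge3$ and $\eta>0$ there are $K\in\K$ and constants $c_1<c_2$ such that $M_K\equiv c_1$ and $|P_K-c_2|\le\eta\,(c_2-c_1)$ on $\Sp$.
\end{theorem}

\begin{remark}
Bonnesen's second question amounts to the case $\eta=0$, and we do not settle it. We also do not know whether $\mathcal U$ can be taken to be all of $\K$, or whether Theorem \ref{three} holds for all $K\in\K\setminus\mathcal U$ when $d\ge4$.
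\end{remark}

The model for Corollary \ref{klee} is V. Guillemin's theorem \cite{Gu} on deformations of Zoll surfaces. The idea of applying the Nash--Moser theorem after inverting $RR^*$, where $R$ is a generalized Radon transform, comes from that paper and from the work of L. Ambrozio, F. Marques and A. Neves \cite{AMN}. What lets us work far from the ball is a geometric fact, Lemma \ref{inside}: {\it the envelope of the maximal hyperplanes always lies inside the body, and any two maximal sections have a common interior point of the body}. It yields what is known in integral geometry as the Bolker condition, \cite{GS}.

Section 2 contains this geometric lemma and the linearization of the problem. The linear system is solved in Section 3. Theorems \ref{main}, \ref{three} and \ref{bon} are proved in Sections 4, 5 and 6.

\section{Reduction to a linear system of integral equations}

Let $K\in\K$ have support function $h$. The function $A_K(u,t)$ is smooth for $-h(-u)<t<h(u)$, and we consider only such $t$.

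\begin{lemma}\label{conc}
Suppose that $\partial_tA_K(u,t_0)=0$. Let $\ell\not\equiv0$ be an affine function that is constant in the direction $u$ and non-negative on $K\cap(u^\perp+t_0u)$. Then
$$
\frac{d^2}{dt^2}\Big|_{t=t_0}\int\limits_{K\cap(u^\perp+tu)}\ell\ <0 .
$$
\end{lemma}

\begin{proof}
Let $D_t$ be the projection to $u^\perp$ of the section at the level $t_0+t$. Replacing $D_t$ by $D_t-tb$, where $b\in u^\perp$, changes $\int_{D_t}\ell$ by $-t(\nabla\ell\cdot b)A_K(u,t_0+t)$. This does not affect the second derivative at $0$. Taking for $b$ the velocity of the centroid of $D_t$ at $t=0$, we may assume that the integral over $D_t$ of {\it every} affine function is stationary at $t=0$.

Let $H(t,\omega)$, $\omega\in\Sp\cap u^\perp$, be the support function of $D_t$. Up to an affine map, the graph of $t\mapsto H(t,\omega)$ is an arc of the boundary of the projection of $K$ to the span of $u$ and $\omega$. This projection is smooth with positive curvature, so $\partial_t^2H<0$.

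For small $|t|$, the function $H(0,\cdot)+t\,\partial_tH(0,\cdot)$ is the support function of a body $\widetilde D_t$, and
$$
\int\limits_{D_t}\ell-\int\limits_{\widetilde D_t}\ell=\frac{t^2}2\int\limits_{\partial D_0}\ell\,\partial_t^2H(0,\omega)+O(t^3),
$$
where $\omega$ is the outer normal to $D_0$. The coefficient of $t^2$ is negative.

The set $\{(t,x):x\in\widetilde D_t\}$ is convex. By Pr\'ekopa's theorem \cite{Pr}, marginals of log-concave functions are log-concave. Hence, for each $c>0$, the function $t\mapsto\int_{\widetilde D_t}(\ell+c)$ is log-concave near $0$. It is stationary at $0$, so its second derivative there is non-positive. It remains to let $c\to0$.
\end{proof}

The choice $\ell\equiv1$ shows that all critical points of $A_K(u,\cdot)$ are non-degenerate maxima. Therefore there is only one, $\tau_K$ is smooth, and the even function
$$
a_K(u)=-\partial_t^2A_K(u,\tau_K(u))
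$$
is positive.

We extend every odd $\tau\in C^\infty(\Sp)$ to $\R^d$ so that $\tau(\lambda\xi)=\lambda\tau(\xi)$ for all real $\lambda$, and put
$$
H_u=\{x:\,x\cdot u=\tau(u)\},\qquad Y=\nabla\tau .
$$
By Euler's identity, $Y(u)\in H_u$. The set $Y(\Sp)$ is the envelope of the hyperplanes $H_u$. We call the pair $(K,\tau)$ {\it admissible} if $Y(\Sp)\subset\operatorname{int}K$.

\begin{lemma}\label{inside}
The pair $(K,\tau_K)$ is admissible for every $K\in\K$. For every admissible pair and all $u\ne\pm v$, the flat $H_u\cap H_v$ meets the compact set $C=\operatorname{conv}Y(\Sp)\subset\operatorname{int}K$.
\end{lemma}

\begin{proof}
Let $\delta$ be the Dirac function and let $\tau=\tau_K$. For all $\xi\neq0$ we have $\int_K\delta'(\tau(\xi)-x\cdot\xi)\,dx=0$. Differentiation in $\xi$ at $\xi=u$ gives
$$
\int\limits_K(Y(u)-x)\,\delta''(\tau(u)-x\cdot u)\,dx=0 .
$$
Thus, for every affine function $\ell$,
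$$
-a_K(u)\,\ell(Y(u))=\frac{d^2}{dt^2}\Big|_{t=\tau(u)}\int\limits_{K\cap(u^\perp+tu)}\ell .
$$
By Lemma \ref{conc}, every non-zero affine function on $H_u$ that is non-negative on $K\cap H_u$ is positive at $Y(u)$. So $Y(u)$ is in the relative interior of $K\cap H_u$, hence in $\operatorname{int}K$.

Suppose that $H_u\cap H_v$ misses $C$. Separate the point $(\tau(u),\tau(v))$ from the planar set $\{(z\cdot u,z\cdot v):z\in C\}$. We find $\alpha,\beta$, which may both be taken non-zero, such that
$$
z\cdot(\alpha u+\beta v)<\alpha\tau(u)+\beta\tau(v)=\tau(\alpha u)-\tau(-\beta v)\qquad\forall z\in C .
$$
This contradicts the mean value theorem for $\tau$ on the segment $[-\beta v,\alpha u]$.
\end{proof}

We shall use the language of R. Hamilton \cite{Ha}. A continuous map $F$ between spaces of smooth functions is {\it tame} if, locally, $\|F(h)\|_{C^m}\le C_m(1+\|h\|_{C^{m+r}})$ with $r$ independent of $m$. It is {\it smooth tame} if it is smooth and tame together with all its derivatives. This class is closed under composition. It contains non-linear differential operators, composition of functions, and inversion of diffeomorphisms, \cite[Section II.2]{Ha}.

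\begin{lemma}\label{fiber}
Let $X$ be a compact manifold, possibly with boundary. The map
$$
(F,w)\ \mapsto\ \int\limits_\Sp w(\cdot,\theta)\,\delta(F(\cdot,\theta))\,d\theta\ \in C^\infty(X)
$$
is smooth tame on the set of $F\in C^\infty(X\times\Sp,\R^k)$ and $w\in C^\infty(X\times\Sp)$ such that $0$ is a regular value of $F(p,\cdot)$ for each $p\in X$.
\end{lemma}

\begin{proof}
We work near a fixed $F_0$ and use a partition of unity. The pieces supported away from $\{F_0=0\}$ contribute nothing. On each of the others, choose coordinates $(p,z)$ in which $F_0=(z_1,\dots,z_k)$. If $\chi$ is a cutoff equal to $1$ on the piece, then $(p,z)\mapsto(p,z+\chi\,(F-F_0,0))$ is a diffeomorphism close to the identity. To compute the integral, we compose with its inverse, multiply by a Jacobian, and integrate over the fixed subspace $z_1=\dots=z_k=0$. Each of these operations is smooth tame.
\end{proof}

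Parameterize $\partial K$ by the outer normal $\theta$. The boundary point $x(\theta)$ and the density $f$ of the surface area $dS=f\,d\theta$ are differential expressions in $h$. By the divergence theorem in the hyperplane,
$$
A_K(u,t)=\frac1{d-1}\int\limits_\Sp(x(\theta)-tu)\cdot\theta\ \delta(t-x(\theta)\cdot u)\,f(\theta)\,d\theta .
$$
We apply Lemma \ref{fiber} to this formula near the graph of $\tau_K$, and then invert $t\mapsto\partial_tA_K(u,t)$. It follows that $\tau_K$, $M_K$ and $a_K$ are smooth tame functions of $h$. So is
$$
\Phi:\K\to C^\infty(\Sp),\qquad \Phi(h)=M_K+\tau_K ,
$$
whose even and odd parts are $M_K$ and $\tau_K$.

For an admissible pair, put $\varphi(u,\theta)=\tau(u)-x(\theta)\cdot u$ and
$$
R_j\psi(u)=\int\limits_\Sp\psi(\theta)\,\delta^{(j)}(\varphi(u,\theta))\,f(\theta)\,d\theta,\qquad j=0,1 .
$$
The function $R_0\psi$ is even and $R_1\psi$ is odd. Under the variation $h+s\psi$ the boundary moves with normal velocity $\psi$. Hence $R_0\psi$ and $R_1\psi$ are the variations of $A_K$ and $\partial_tA_K$ at $t=\tau(u)$. With $\tau=\tau_K$ we get
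\begin{equation}\label{der}
d\Phi(h)\psi=R_0\psi+a_K^{-1}R_1\psi .
\end{equation}
Thus we are led to the system $R_0\psi=g_0$, $R_1\psi=g_1$, with $g_0$ even and $g_1$ odd.

\section{Solution of the linear system}

Let $D=(1-\Delta)^{1/2}$, where $\Delta$ is the spherical Laplacian, and let $Jg(u)=g(-u)$. We combine the two equations into the operator
$$
\E=D^{(d-2)/2}R_0+D^{(d-4)/2}R_1 .
$$

\begin{proposition}\label{fred}
For every admissible pair, $\E$ is a Fredholm operator of index $0$ on $L^2(\Sp)$. The kernels of $\E$ and $\E^*$ consist of smooth functions, and $\psi$ is smooth whenever $\E\psi$ is. If $\tau\equiv0$, then $\E$ is invertible.
\end{proposition}

\begin{proof}
We use the following facts, \cite[Sections 25.2, 25.3]{Ho}. A Fourier integral operator of order $m$ associated with a homogeneous canonical diffeomorphism maps $H^s$ to $H^{s-m}$. If it is elliptic, it has a two-sided parametrix associated with the inverse diffeomorphism. Under composition, the diffeomorphisms compose and the principal symbols multiply. Below, $\sim$ means equality modulo an operator with a smooth kernel.

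Let $\chi$ be a smooth function equal to $0$ for $\sigma\le0$ and to $1$ for $\sigma\ge1$, and put
$$
F_j\psi(u)=\frac1{2\pi}\int\limits_\Sp\int\limits_0^\infty(i\sigma)^j\chi(\sigma)\,e^{i\sigma\varphi(u,\theta)}\,\psi(\theta)f(\theta)\,d\sigma\,d\theta .
$$
Since $\varphi$ is odd in $u$, we have $R_j\sim(1+(-1)^jJ)F_j$. View $\psi$ as a function on $\partial K$. The canonical relation of $F_j$ consists of the pairs of covectors
$$
\big(u,\ \sigma(Y(u)-x)\big),\quad\big(x,\ \sigma u|_{T_x\partial K}\big),\qquad x\in\partial K\cap H_u,\quad\sigma>0 .
$$
Both covectors are non-zero by admissibility. We claim that either of them can be prescribed arbitrarily, and that it determines $(u,x,\sigma)$ uniquely and smoothly.

For the first covector, this holds because every ray in $H_u$ starting at $Y(u)$ crosses $\partial K$ exactly once, and transversally. For the second, fix $x=x(\theta)$ and a non-zero $\xi\perp\theta$. We need $\sigma u=\xi+s\theta$, where $s$ is a zero of the function
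$$
s\mapsto x\cdot(\xi+s\theta)-\tau(\xi+s\theta).
$$
Its derivative $(x-Y(\xi+s\theta))\cdot\theta$ is bounded below by a positive constant, which proves the claim.

So $F_0$ and $F_1$ are elliptic operators of orders $-(d-2)/2$ and $-(d-4)/2$, associated with the same canonical diffeomorphism. The ratio of their symbols is $i\sigma$. With $U=D^{(d-2)/2}F_0$ we obtain
$$
\E\sim TU,\qquad T=(1+J)+i(1-J)Q,
$$
where $Q$ is a pseudodifferential operator of order $0$ with positive principal symbol. The operator $Q'=JQJ$ has the same property. Hence $Q+Q'$ has a parametrix $W$, and $JW\sim WJ$. If $g_0$ and $g_1$ denote the even and the odd parts of $g$, direct substitution shows that
$$
g\mapsto W(Q'g_0-ig_1)
$$
is a two-sided parametrix of $T$. Thus $\E$ has a two-sided parametrix $\mathcal P$, bounded on every $H^s$. This proves the Fredholm property and the smoothness assertions.

Let now $\tau\equiv0$, so that $0\in\operatorname{int}K$. Write $x=\rho(\omega)\omega$, $\omega\in\Sp$, and $\psi\,dS=\widetilde\psi\,d\omega$. Then
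$$
R_j\psi=\mathcal R_j(\rho^{-1-j}\widetilde\psi),\qquad\text{where}\quad\mathcal R_jg(u)=\int\limits_\Sp g(\omega)\,\delta^{(j)}(-\omega\cdot u)\,d\omega .
$$
By the Funk--Hecke formula, $\mathcal R_j$ multiplies the spherical harmonics of degree $m$ by a non-zero multiple of $p_m^{(j)}(0)$, where $p_m$ is the Gegenbauer polynomial. This polynomial has the parity of $m$ and simple zeros, so the multiplier is non-zero exactly when $m-j$ is even.

Further, the even part of $\rho^{-1}\widetilde\psi$ and the odd part of $\rho^{-2}\widetilde\psi$ can be prescribed arbitrarily, and they determine $\widetilde\psi$. Indeed, at each pair of antipodal points they give a non-singular $2\times2$ system. Hence $\E$ is injective and has dense range, so it is invertible.

In the general case, translate $K$ together with the hyperplanes $H_u$ so that $0\in\operatorname{int}K$. This does not change $\E$. All pairs $(K,s\tau)$, $0\le s\le1$, are admissible, and the construction of $\mathcal P$ can be carried out smoothly in $s$. The index equals $\operatorname{tr}(1-\mathcal P\E)-\operatorname{tr}(1-\E\mathcal P)$, \cite[Section 19.1]{Ho}. It is therefore continuous in $s$, and it vanishes at $s=0$.
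\end{proof}

The Nash--Moser theorem, \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}, reads as follows. Let $F$ be a smooth tame map from an open subset of $C^\infty(\Sp)$ to $C^\infty(\Sp)$. Suppose that $dF(h)$ is bijective for all $h$ near $h_0$, and that $(h,g)\mapsto dF(h)^{-1}g$ is continuous and tame. Then $F$ is a {\it local diffeomorphism} at $h_0$: it maps a neighborhood of $h_0$ bijectively onto a neighborhood of $F(h_0)$, and the inverse is smooth tame.

The operator $\E$ need not depend continuously on $h$ in the operator norm. The second part of Lemma \ref{inside} will show that $\E\E^*$ does.

\begin{proposition}\label{nm}
Let $h_0\in\K$, and let $\Pi$ be an operator of finite rank with a smooth kernel, possibly zero. If $d\Phi(h_0)+\Pi$ is bijective on $C^\infty(\Sp)$, then $\Phi+\Pi$ is a local diffeomorphism at $h_0$.
\end{proposition}

\begin{proof}
Throughout the proof $\tau=\tau_K$. For $w\in C^\infty(\Sp\times\Sp)$, put
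$$
R[w]\psi(u)=\int\limits_\Sp w(u,\theta)\,\psi(\theta)\,\delta(\varphi(u,\theta))\,d\theta .
$$
By Lemma \ref{fiber}, both $R[w]\psi$ and $R[w]^*\psi$ are smooth tame in $(h,w,\psi)$.

Let $\Omega_l$ run over the rotation fields $u_i\partial_j-u_j\partial_i$, $i<j$, acting in the variable $u$. We have $|Y-x|^2=\varphi^2+\sum_l(\Omega_l\varphi)^2>0$ and $\varphi^2\delta'(\varphi)=0$. Hence, with $c_l=\Omega_l\varphi/|Y-x|^2$,
$$
\delta'(\varphi)=\sum_l\Big(\Omega_l\big(c_l\,\delta(\varphi)\big)-(\Omega_lc_l)\,\delta(\varphi)\Big).
$$
It follows that $\E=\sum_iP_iR[w_i]$. Here the sum is finite, the $P_i$ are fixed pseudodifferential operators of order at most $(d-2)/2$, and the weights $w_i$ are smooth tame in $h$.

To compute the kernel of $R[w_i]R[w_j]^*$ at $(u,v)$, write $v=u\cos\alpha+e\sin\alpha$, where $(u,e,\alpha)$ belongs to the compact manifold
$$
X=\{(u,e,\alpha):\ u,e\in\Sp,\ e\perp u,\ 0\le\alpha\le\pi\}.
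$$
Then
$$
\varphi(v,\theta)=\varphi(u,\theta)\cos\alpha+(b-x(\theta)\cdot e)\sin\alpha,\qquad b=\frac{\tau(v)-\tau(u)\cos\alpha}{\sin\alpha}.
$$
Since $\tau$ is odd, $b$ is smooth on $X$ and depends tamely on $\tau$. The kernel equals $k_{ij}/\sin\alpha$, where
\begin{equation}\label{ker}
k_{ij}(u,e,\alpha)=\int\limits_\Sp w_i(u,\theta)\,w_j(v,\theta)\,\delta(\varphi(u,\theta))\,\delta(b-x(\theta)\cdot e)\,d\theta .
\end{equation}
The points $v=\pm u$ carry no mass, because $R[w_j]^*$ integrates over manifolds of dimension $d-2\ge1$.

By Lemma \ref{inside}, the flat $\{x\cdot u=\tau(u),\ x\cdot e=b\}$ meets $C$ when $0<\alpha<\pi$. By compactness, it also does when $\alpha=0$ or $\alpha=\pi$. So it is always transversal to $\partial K$, and Lemma \ref{fiber} shows that $k_{ij}\in C^\infty(X)$ is smooth tame in $h$.

For $k\in C^\infty(X)$, let $\Op(k)$ be the operator with the kernel $k/\sin\alpha$. Near the diagonal, in local coordinates $(u,z)$ with $z=v-u$, the derivatives $\partial_u^\beta\partial_z^\gamma$ of this kernel are $O(|z|^{-1-|\gamma|})$. A dyadic decomposition in $z\in\R^{d-1}$ shows that its Fourier transform in $z$ is a symbol of order $2-d$. The same holds near $v=-u$ after composing with $J$. Consequently, for some fixed $r$,
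\begin{equation}\label{op}
\|\Op(k)\|_{H^{-(d-2)/2}\to H^{(d-2)/2}}\le C_0\|k\|_{C^r},
\end{equation}
and
\begin{equation}\label{gram}
\E\E^*=\sum_{i,j}P_i\Op(k_{ij})P_j^* .
\end{equation}
In particular, $\E\E^*$ is a norm-continuous function of $h$.

By (\ref{der}), $\E=\Theta\,d\Phi(h)$, where $\Theta$ acts as $D^{(d-2)/2}$ on even functions and as $D^{(d-4)/2}a_K$ on odd ones. Put
$$
\widetilde\E=\E+\Theta\Pi,\qquad G=\widetilde\E\widetilde\E^* .
$$
Then $G$ differs from (\ref{gram}) by an operator whose kernel $k_0\in C^\infty(\Sp\times\Sp)$ is smooth tame in $h$. By the assumption and Proposition \ref{fred}, $G$ is invertible on $L^2$ for $h=h_0$. So $\|G^{-1}\|$ is bounded for $h$ near $h_0$. For such $h$ the operator $\widetilde\E$ is onto. Its index is zero, so it is bijective on $L^2$, and hence on $C^\infty$. Moreover,
$$
(d\Phi(h)+\Pi)^{-1}=\widetilde\E^*G^{-1}\Theta .
$$

It remains to estimate $G^{-1}$. Let $N_m$ be $1$ plus the sum of the $C^{r+m}$ norms of $k_0$ and all $k_{ij}$. We may assume that $N_0$ is bounded. Conjugating $\Op(k)$ by a rotation $\gamma$ amounts to rotating $k$, and the commutator of $P_i$ with a vector field has the same order as $P_i$. By (\ref{op}), the map $\gamma\mapsto\gamma G\gamma^{-1}$ is therefore smooth on $SO(d)$ in the operator norm, with derivatives of order $m$ bounded by $C_mN_m$.

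The derivatives of order $m$ of $\gamma G^{-1}\gamma^{-1}$ are then bounded by sums of products $C_mN_{m_1}\cdots N_{m_p}$ with $m_1+\dots+m_p=m$. By interpolation, they are bounded by $C_mN_m$ as well. Now differentiate $\gamma G^{-1}g=(\gamma G^{-1}\gamma^{-1})\gamma g$ and interpolate once more:
$$
\|G^{-1}g\|_{H^m}\le C_m\sum_{j=0}^mN_j\|g\|_{H^{m-j}}\le C_m'\big(\|g\|_{H^m}+N_m\|g\|_{L^2}\big).
$$
This is a tame estimate. The function $G^{-1}g$ is continuous in $(h,g)$ with values in $L^2$, hence, by interpolation, with values in every $H^m$. The Nash--Moser theorem applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\mathcal U$ be the set of $K\in\K$ for which the operator $\E$ of the pair $(K,\tau_K)$ is invertible. By Proposition \ref{nm} with $\Pi=0$, the map $\Phi$ is a local diffeomorphism at each point of $\mathcal U$. This is the property claimed in the theorem.

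A centrally symmetric body has $\tau_K\equiv0$ after a translation, so it belongs to $\mathcal U$ by Proposition \ref{fred}. Since the index of $\E$ is zero, $K\in\mathcal U$ if and only if $\E\E^*$ is invertible. This operator is norm-continuous in $h$, so $\mathcal U$ is open.

To prove density, it suffices to approximate a real-analytic $h\in\K$ by elements of $\mathcal U$. Put $h_s=1-s+sh\in\K$, $0\le s\le1$. The corresponding functions $A_K$, $\tau_K$, $w_i$, $b$ and $k_{ij}$ are real-analytic jointly in $s$ and the other variables. Indeed, each integral involved is taken over the intersection of $\partial K$ with a flat meeting $\operatorname{int}K$. Locally in the parameters, radial projection from an interior point of the flat turns it into the integral of an analytic function over a fixed sphere.

By (\ref{op}) and (\ref{gram}), the operators $\E\E^*$ form a real-analytic family of Fredholm operators, invertible at $s=0$. By the analytic Fredholm theorem, they are invertible for all but finitely many $s\in[0,1]$. Letting $s\to1$ completes the proof. \qed

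\medskip

{\bf Proof of Corollary \ref{klee}}. The first assertion is Theorem \ref{main} with $K_0=B$ and $M=M_B$. For the ball, $R_0$ annihilates odd functions. Hence $\tau=d\Phi(1)\phi$ is odd, and we can take $K_\varepsilon=\Phi^{-1}(M_B+\varepsilon\tau)$. \qed

\section{The case $d=3$}

Fix $K\in\K$ with support function $h_0$, and let $\tau=\tau_K$. By Proposition \ref{fred}, the range of $R_0+R_1$ on $C^\infty(\Sp)$ is the annihilator of a finite-dimensional space $\mathcal W$ of smooth functions. Let $\V$ be the space of even functions in $\mathcal W$. Then the range of $R_0$ consists of the even smooth functions orthogonal to $\V$.

We shall remove this obstruction by means of the second variation of $M_K$. For $\psi\in C^\infty(\Sp)$, let $K_s$ have the support function $h_0+s\psi$. Define $q(\psi)\in\V^*$ by
$$
q(\psi)(\nu)=\frac{d^2}{ds^2}\Big|_{s=0}\int\limits_\Sp\nu\,M_{K_s}\,du,\qquad\nu\in\V .
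$$

\begin{lemma}\label{second}
For each $\nu\in\V$ there is a smooth function $\mu_\nu$ such that
$$
q(\psi)(\nu)=\int\limits_\Sp\nu\,\frac{(R_1\psi)^2}{a_K}\,du+\int\limits_\Sp\mu_\nu\,\psi^2\,d\theta .
$$
\end{lemma}

\begin{proof}
Since $M_{K_s}(u)$ is a non-degenerate maximum in $t$, at $s=0$ we have
$$
\partial_s^2M_{K_s}(u)=\frac{(R_1\psi(u))^2}{a_K(u)}+\partial_s^2A_{K_s}(u,\tau(u)).
$$
The function $\Lambda(x)=\int_\Sp\nu(u)\,\delta(\tau(u)-x\cdot u)\,du$ is smooth outside $Y(\Sp)$, in particular near $\partial K$. It satisfies
$$
\frac d{ds}\int\limits_\Sp\nu(u)A_{K_s}(u,\tau(u))\,du=\int\limits_\Sp\psi(\theta)\,\Lambda(x_s(\theta))\,f_s(\theta)\,d\theta .
$$
Because $\nu$ is orthogonal to the range of $R_0$, the function $\Lambda$ vanishes on $\partial K$. So the derivative of the right hand side at $s=0$ involves only the normal velocity, which is $\psi$. We get the formula with $\mu_\nu(\theta)=f(\theta)\,\theta\cdot\nabla\Lambda(x(\theta))$.
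\end{proof}

A zero of a quadratic map is called {\it regular} if the differential at that point is onto. The use of regular zeros of the Hessian to solve degenerate equations is standard, see \cite[Chapter 20]{AS}.

\begin{lemma}\label{zero}
Let $d=3$. For every sufficiently large $m$ there are linearly independent $\psi_1,\dots,\psi_m\in C^\infty(\Sp)$ with $R_0\psi_j=0$ such that the restriction of $q$ to their span has a regular zero.
\end{lemma}

\begin{proof}
Every non-zero $\nu\in\V$ is orthogonal to the positive function $R_01$, so it changes sign. Hence $0$ is an interior point of the convex hull of the evaluation functionals $\mathrm{ev}_u\in\V^*$. For all large $m$ we can thus choose $u_1,\dots,u_m$, with all $\pm u_j$ distinct, and $\lambda_j>0$ such that the $\mathrm{ev}_{u_j}$ span $\V^*$ and $\sum_j\lambda_j\mathrm{ev}_{u_j}=0$. The quadratic map
$$
q_0(y)=\sum_jy_j^2\,\mathrm{ev}_{u_j},\qquad y\in\R^m,
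$$
has the regular zero $y_j=\sqrt{\lambda_j}$.

Take odd smooth functions $g_j\perp\mathcal W$, supported in the disjoint caps of small radius $\varepsilon$ around $\pm u_j$, with $\int g_j^2/a_K=1$. Let $\psi_j\perp\ker\E$ solve $R_0\psi_j=0$, $R_1\psi_j=g_j$. These functions are linearly independent.

As $\varepsilon\to0$, the $g_j$ tend to $0$ weakly in $L^2$. {\it Since $d=3$}, we have $\E\psi_j=D^{-1/2}g_j$, and $D^{-1/2}$ is compact. Therefore $\|\psi_j\|_{L^2}\to0$. By Lemma \ref{second}, the quadratic maps $y\mapsto q(\sum_jy_j\psi_j)$ converge to $q_0$. So they have regular zeros for small $\varepsilon$.
\end{proof}

{\bf Proof of Theorem \ref{three}}. The index of $d\Phi(h_0)$ is zero. Hence there is an operator $\Pi$ of finite rank with a smooth kernel such that $d\Phi(h_0)+\Pi$ is bijective.

Let $E$ be a finite-dimensional space of even smooth functions containing $\V$ and the even parts of all functions in the range of $\Pi$. Add to $\psi_1,\dots,\psi_m$ finitely many functions whose images under $R_0$ span $E\cap\V^\perp$. Choose a finite-dimensional space $O$ of odd smooth functions so large that $E\oplus O$ contains the range of $\Pi$, as well as the images of all these functions under $d\Phi(h_0)$.

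Consider
$$
\mathcal N=\{h\ \text{near}\ h_0:\ \Phi(h)-\Phi(h_0)\in E\oplus O\}.
$$
This set does not change if $\Phi$ is replaced by $\Phi+\Pi$. By Proposition \ref{nm}, it is a finite-dimensional manifold with tangent space $d\Phi(h_0)^{-1}(E\oplus O)$ at $h_0$. The smooth map $\Psi(K')=M_{K'}-M_K$ sends $\mathcal N$ to $E$. Its differential at $h_0$ has range $E\cap\V^\perp$, and its kernel $Z$ contains $\psi_1,\dots,\psi_m$.

The component of $\Psi$ in $E\cap\V^\perp$ vanishes on a submanifold of $\mathcal N$ tangent to $Z$. Parameterize it as $h_0+z+O(|z|^2)$, $z\in Z$. On this submanifold the remaining component, viewed as an element of $\V^*$, is
$$
\Psi_1(z)=\tfrac12q(z)+O(|z|^3).
$$
The quadratic term of the parameterization does not contribute, because $\V$ annihilates the range of $R_0$.

The maps $2\varepsilon^{-2}\Psi_1(\varepsilon z)$ converge to $q(z)$ in $C^1$ on bounded sets. By Lemma \ref{zero} and the implicit function theorem, the zero set of $\Psi$ contains manifolds of dimension at least $m-\dim\V$, arbitrarily close to $h_0$. Here $m$ is as large as we please. The bodies congruent to $K$ form a smooth image of the six-dimensional group of isometries, so they cannot fill a manifold of dimension greater than six. \qed

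\section{Proof of Theorem \ref{bon}}

Let $\phi$ be odd, and let $K_\varepsilon$ be the bodies from Corollary \ref{klee}. Denote by $h_\varepsilon$ their support functions, extended to $\R^d$ by positive homogeneity. For $u\in\Sp$, let $V_\phi(u)$ be the variance of $\partial_u\phi(\omega)$, where $\omega$ is uniformly distributed on $\Sp\cap u^\perp$.

\begin{lemma}\label{var}
Uniformly in $u\in\Sp$,
$$
P_{K_\varepsilon}(u)-M_{K_\varepsilon}(u)=\tfrac12\,\varepsilon^2\,|\Sp^{d-2}|\,V_\phi(u)+O(\varepsilon^3).
$$
\end{lemma}

\begin{proof}
The projection $K_\varepsilon|u^\perp$ has the support function $h_\varepsilon(\omega)$. For bounded $t$, the section at the level $\varepsilon t$ has the support function
$$
\min_s\big(h_\varepsilon(\omega+su)-\varepsilon ts\big)=h_\varepsilon(\omega)-\tfrac12\varepsilon^2(\partial_u\phi(\omega)-t)^2+O(\varepsilon^3).
$$
Indeed, the minimum is attained at $s=O(\varepsilon)$, where
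$$
h_\varepsilon(\omega+su)=h_\varepsilon(\omega)+\varepsilon s\,\partial_u\phi(\omega)+\tfrac12s^2+O(\varepsilon^3).
$$
These expansions can be differentiated in $\omega$. By the first variation formula for the volume,
$$
P_{K_\varepsilon}(u)-A_{K_\varepsilon}(u,\varepsilon t)=\frac{\varepsilon^2}2\int\limits_{\Sp\cap u^\perp}(\partial_u\phi-t)^2\,d\omega+O(\varepsilon^3).
$$
Since $\tau_{K_\varepsilon}=O(\varepsilon)$, it remains to minimize over bounded $t$.
\end{proof}

Fix a large integer $N$. Let $e_1,\dots,e_{Nd}\in\Sp$ be a small generic perturbation of $N$ copies of an orthonormal basis. We may assume that the vectors $e_j$ and $e_j\pm e_k$, $j<k$, span pairwise distinct lines. We may also assume that the numbers $u_j=e_j\cdot u$ satisfy $|\sum_ju_j^2-N|\le1$ for all $u\in\Sp$. Take
$$
\phi(\theta)=\frac1\lambda\sum_j\sin(\lambda\,e_j\cdot\theta),\qquad\text{so that}\qquad\partial_u\phi(\omega)=\sum_ju_j\cos(\lambda\,e_j\cdot\omega).
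$$
If $I(\xi)$ is the average of $\cos(\lambda\,\xi\cdot\omega)$ over $\Sp\cap u^\perp$, then
\begin{align*}
V_\phi(u)={}&\frac12\sum_ju_j^2\big(1+I(2e_j)\big)-\Big(\sum_ju_jI(e_j)\Big)^2\\
&+\sum_{j<k}u_ju_k\big(I(e_j+e_k)+I(e_j-e_k)\big).
\end{align*}
We have $|I|\le1$. Since $d\ge3$, also $I(\xi)\to0$ as $\lambda\to\infty$, uniformly in $u$ outside any fixed neighborhood of the line $\R\xi$. Each $u$ is close to at most one of our lines. Hence, for large $\lambda$,
$$
\Big|V_\phi(u)-\frac N2\Big|\le3\qquad\forall u\in\Sp .
$$
Fix such a $\lambda$ and put $c_1=M_B$, $c_2=c_1+\frac14\varepsilon^2N|\Sp^{d-2}|$. Then $M_{K_\varepsilon}\equiv c_1$, and by Lemma \ref{var},
$$
|P_{K_\varepsilon}-c_2|\le\frac7N\,(c_2-c_1)
$$
for all small $\varepsilon>0$. Choosing $N\ge7/\eta$ proves the theorem. \qed

\end{document}
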